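# Linial's conjectures hold: the Greene–Kleitman inequalities for all digraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

In 1981 Linial conjectured that every digraph $D$ satisfies $\pi_k(D)\le\alpha_k(D)$ and $\chi_k(D)\le\lambda_k(D)$ for every positive integer $k$. These inequalities generalize the Gallai–Milgram and Gallai–Roy theorems, and they extend the Greene–Kleitman and Greene theorems from posets to digraphs. We prove both conjectures, in a weighted form and with a polynomial-time algorithm. For all $k$ and all weights, the paths can be taken from one acyclic subdigraph, obtained by deleting the back arcs of an arbitrary depth-first search. We also disprove the Begin–End conjecture of Sambinelli, Nunes da Silva and Lee, another proposed refinement of the Gallai–Milgram theorem, with a digraph on nine vertices.

## 1. Introduction

Digraphs are finite, nonempty and loopless, and may contain pairs of opposite arcs. Paths are directed and nonempty, and $|P|$ is the number of vertices of a path $P$. A *path packing* is a possibly empty set $\mathcal P$ of vertex-disjoint paths, and $V(\mathcal P)$ is the set of vertices it covers. A *path partition* is a packing that covers every vertex. A vertex set is *stable* if no arc has both ends in it. A *colouring* is a partition of the vertex set into stable sets.

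For a digraph $D$ and an integer $k\ge1$, define:

- $\pi_k(D)$, the minimum of $\sum_{P\in\mathcal P}\min\{|P|,k\}$ over all path partitions $\mathcal P$;
- $\alpha_k(D)$, the maximum number of vertices covered by $k$ stable sets;
- $\chi_k(D)$, the minimum of $\sum_{C\in\mathcal C}\min\{|C|,k\}$ over all colourings $\mathcal C$;
- $\lambda_k(D)$, the maximum number of vertices covered by at most $k$ disjoint paths.

The two sums are called the *$k$-norms* of $\mathcal P$ and $\mathcal C$. We write $\alpha=\alpha_1$ and $\lambda=\lambda_1$.

If $D$ is the digraph of a partial order, then $\pi_k(D)=\alpha_k(D)$ by the theorem of Greene and Kleitman [13], and $\chi_k(D)=\lambda_k(D)$ by the theorem of Greene [12]. For arbitrary digraphs, Gallai and Milgram [11] proved $\pi_1\le\alpha_1$, and Gallai [10] and Roy [17] proved $\chi_1\le\lambda_1$, as did Hasse and Vitaver. Linial [16] proposed the following common generalizations.

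**Linial's conjecture.** $\pi_k(D)\le\alpha_k(D)$ for every digraph $D$ and every $k\ge1$.

**Linial's dual conjecture.** $\chi_k(D)\le\lambda_k(D)$ for every digraph $D$ and every $k\ge1$.

### Previous results

Both conjectures were known for acyclic digraphs, by work of Linial [16], Aharoni, Hartman and Hoffman [1], Cameron [5] and Saks [18]. Both were also known for locally in-semicomplete digraphs [19]. Beyond $k=1$, the first conjecture was known in the following cases, among others:

- $k=2$ (Berger and Hartman [4]);
- $k\ge\lambda(D)-3$ (Herskovics [15]);
- $D$ strongly connected and $k\ge\lambda(D)-\sqrt{\lambda(D)}$ (Sebő [23]);
- $D$ a spine digraph (Sambinelli, Nunes da Silva and Lee [20]).

Hartman [14] surveys the earlier work. In 2026, de Paula Silva, Nunes da Silva and Lee [8] recorded both conjectures as open. They proved the relaxations in which stable sets are replaced by sets inducing acyclic subdigraphs.

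### New results

We prove both conjectures. Depth-first search and its back arcs are recalled in Section 2.

**Theorem 1.** *Let $D$ be a digraph, and let $H$ be obtained from $D$ by deleting the back arcs of any depth-first search. Then, for every $k\ge1$,*
$$\pi_k(D)\le\pi_k(H)\le\alpha_k(D)\qquad\text{and}\qquad\chi_k(D)\le\lambda_k(H)\le\lambda_k(D).$$

Theorem 1 follows from a weighted statement. Let $V=V(D)$ and $w:V\to\mathbb Z_{\ge0}$, and write $w(X)=\sum_{v\in X}w(v)$. A sequence $S_1,\dots,S_k$ of possibly empty subsets of $V$ is *$w$-bounded* if each vertex $v$ lies in $S_i$ for at most $w(v)$ indices $i$.

**Theorem 2.** *Let $D$ and $H$ be as in Theorem 1, and let $w:V\to\mathbb Z_{\ge0}$.*

*(a) For every integer $k\ge1$ there are a path packing $\mathcal P$ of $H$ and a $w$-bounded sequence $S_1,\dots,S_k$ of stable sets of $D$ such that*
$$\sum_{i=1}^k|S_i|\ \ge\ k|\mathcal P|+w\big(V\setminus V(\mathcal P)\big).$$

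*(b) For every integer $r\ge1$ there are an integer $k\ge0$, a packing $\mathcal P$ of at most $r$ paths of $H$, and a $w$-bounded sequence $S_1,\dots,S_k$ of stable sets of $D$ such that*
$$\sum_{i=1}^k|S_i|\ \ge\ kr+w\big(V\setminus V(\mathcal P)\big).$$

Section 5 gives three consequences. One of them is that a single integer partition bounds all the numbers $\lambda_r(D)$ from below, while its conjugate bounds all the numbers $\alpha_k(D)$ from below.

A second line of work, begun by Berge [3], asks when the stable set in the Gallai–Milgram theorem can be prescribed. Berge's conjectured answer was disproved in [6], which left open the related Begin–End conjecture. Section 6, which is independent of the rest of the paper, disproves that conjecture. Section 7 discusses the orthogonality conjectures of Berge and of Aharoni, Hartman and Hoffman. These strengthen Linial's conjectures, and we do not prove them.

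### Method

Linear programming duality for path packings in the acyclic digraph $H$ produces $k$ sets that are stable in $H$. This step is classical; see Frank [9] and [1, 5, 16]. Passing to an acyclic spanning subdigraph is also familiar from the usual proof of the Gallai–Roy theorem.

The difficulty is that these $k$ sets may contain deleted arcs of $D$. However, the dual objective value equals their total size *minus* certain correction terms. Our key observation, Lemma 4, is that when the deleted arcs are back arcs, the correction terms pay for all the vertices that must be discarded to make the sets stable in $D$.

## 2. Depth-first search and stable sets

A depth-first search [24] of $D$ builds a spanning forest $F$ of rooted trees, with arcs directed away from the roots. It maintains a *current path*, initially empty, and repeats the following steps until every vertex is finished.

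- If the current path is empty, start it at an unvisited vertex, which becomes a root of $F$.
- If the last vertex $u$ of the current path has an unvisited out-neighbour $v$, append $v$ to the path and add the arc $uv$ to $F$.
- If $u$ has no unvisited out-neighbour, remove $u$ from the current path and declare it *finished*.

If $u\ne v$ and $F$ has a path from $u$ to $v$, then $u$ is an *ancestor* of $v$, and $v$ is a *descendant* of $u$. When the current path is nonempty, it consists of its last vertex and all the ancestors of that vertex. An arc $uv$ of $D$ is a *back arc* if $v$ is an ancestor of $u$.

Throughout Sections 2–5, we fix such a search, put $n=|V|$, and let $H$ be the spanning subdigraph obtained by deleting all back arcs. The following fact is standard.

**Lemma 3.** *The digraph $H$ is acyclic and contains $F$.*

*Proof.* No arc of $F$ is a back arc, so $F\subseteq H$.

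Let $uv$ be an arc of $H$. At the moment $u$ is finished, $v$ has been visited. If $v$ were unfinished, it would lie on the current path, and $uv$ would be a back arc. Hence $v$ is finished before $u$. Finishing times therefore strictly decrease along the arcs of $H$, so $H$ is acyclic. ∎

**Lemma 4.** *Let $X,Y\subseteq V$, and suppose that every arc of $H$ with tail in $X$ has its head in $Y$. Then $X\setminus Y$ contains a stable set of $D$ of size at least $|X|-|Y|$.*

*Proof.* Put $U=X\setminus Y$ and $N=Y\setminus X$, and let
$$S=\{u\in U:\ \text{no descendant of $u$ lies in }U\}.$$

We first show that $S$ is stable in $D$. Suppose $uv$ is an arc of $D$ with $u,v\in S$. Since $u\in X$ and $v\notin Y$, this arc is not in $H$, so it is a back arc. Then $u\in U$ is a descendant of $v$, contradicting $v\in S$.

We next construct an injection $f:U\setminus S\to N$. Let $t\in U\setminus S$. Choosing a nearest descendant of $t$ in $U$ gives a path
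$$t=v_0,v_1,\dots,v_m\qquad(m\ge1)$$
in $F$ with $v_m\in U$ and $v_1,\dots,v_{m-1}\notin U$. By Lemma 3, this is a path of $H$.

Since $v_m\notin Y$, the hypothesis gives $v_{m-1}\notin X$. Let $j$ be the least index with $v_j\notin X$. As $v_0\in X$, we have $1\le j\le m-1$. Since $v_{j-1}\in X$, the hypothesis gives $v_j\in Y$. Thus $v_j\in N$, and we set $f(t)=v_j$.

The vertex $t$ is the nearest ancestor of $f(t)$ that lies in $U$. Every vertex has at most one parent in $F$, so $f(t)$ determines $t$. Hence $f$ is injective, and
$$|S|\ge|U|-|N|=|X|-|Y|.\qquad∎$$

## 3. Potentials

Fix $w:V\to\mathbb Z_{\ge0}$. For an integer $k\ge0$, a *$k$-potential* is a pair of functions $a,b:V\to\mathbb Z$ such that

- **(P1)** $a(v)\ge0$ and $b(v)\le k$ for every vertex $v$;
- **(P2)** $b(u)\le a(v)$ for every arc $uv$ of $H$;
- **(P3)** $b(v)-a(v)\le w(v)$ for every vertex $v$.

Its *value* is
$$\operatorname{val}(a,b)=\sum_{v\in V}\big(b(v)-a(v)\big).$$
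Individual terms of this sum may be negative.

**Lemma 5.** *For every $k$-potential $(a,b)$ there is a $w$-bounded sequence $S_1,\dots,S_k$ of stable sets of $D$ with $\sum_{i=1}^k|S_i|\ge\operatorname{val}(a,b)$.*

*Proof.* For $1\le i\le k$, let
$$X_i=\{v:b(v)\ge i\},\qquad Y_i=\{v:a(v)\ge i\}.$$
By (P2), every arc of $H$ with tail in $X_i$ has its head in $Y_i$. Lemma 4 gives a stable set $S_i\subseteq X_i\setminus Y_i$ of $D$ with $|S_i|\ge|X_i|-|Y_i|$.

If $v\in S_i$, then $a(v)<i\le b(v)$. By (P3) and $w(v)\ge0$, at most $w(v)$ integers $i$ satisfy this. So the sequence is $w$-bounded.

By (P1), a vertex $v$ lies in exactly $\max\{b(v),0\}$ of the sets $X_i$, and in exactly $\min\{a(v),k\}$ of the sets $Y_i$. Therefore
$$\sum_{i=1}^k|S_i|\ \ge\ \sum_{v\in V}\big(\max\{b(v),0\}-\min\{a(v),k\}\big)\ \ge\ \operatorname{val}(a,b).\qquad∎$$

To find potentials of large value, we use the duality theorem for the assignment problem; see [22, Chapter 17].

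**Egerváry's theorem.** *Let a bipartite graph with sides $L$ and $R$, possibly with parallel edges, have a perfect matching and integer edge costs $c$. Then there are functions $b:L\to\mathbb Z$ and $a:R\to\mathbb Z$ such that*

- *$b(x)-a(y)\le c(e)$ for every edge $e$ with ends $x\in L$ and $y\in R$;*
- *$\sum_{x\in L}b(x)-\sum_{y\in R}a(y)$ equals the minimum cost of a perfect matching.*

Since $|L|=|R|$, both properties are preserved when the same integer is added to all values of $a$ and $b$. We call this *shifting*.

**Lemma 6.**

*(a) For every $k\ge1$ there are a path packing $\mathcal P$ of $H$ and a $k$-potential of value $k|\mathcal P|+w(V\setminus V(\mathcal P))$.*

*(b) For every $r\ge1$ there are an integer $k\ge0$, a packing $\mathcal P$ of at most $r$ paths of $H$, and a $k$-potential of value at least $kr+w(V\setminus V(\mathcal P))$.*

*Proof.* Let $B$ be the bipartite graph with left side $V^+=\{v^+:v\in V\}$, right side $V^-=\{v^-:v\in V\}$, and the following edges:

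- an edge $u^+v^-$ of cost $0$ for each arc $uv$ of $H$;
- an edge $v^+v^-$ of cost $w(v)$ for each $v\in V$.

Every matching $M$ of $B$ defines a path packing $\mathcal P_M$ of $H$, as follows. Let $Z=\{v:v^+v^-\in M\}$. The other $|M|-|Z|$ edges of $M$ correspond to arcs of $H-Z$. At most one of these arcs enters each vertex, and at most one leaves it. Since $H$ is acyclic, these arcs form a path partition $\mathcal P_M$ of $H-Z$, with one-vertex paths allowed. It has $(n-|Z|)-(|M|-|Z|)$ paths. Hence
$$|\mathcal P_M|=n-|M|,\qquad c(M)=w\big(V\setminus V(\mathcal P_M)\big).\tag{1}$$

In each part we apply Egerváry's theorem to a supergraph of $B$, and write $b(v)=b(v^+)$ and $a(v)=a(v^-)$. The inequalities for the edges of $B$ are then exactly (P2) and (P3).

(a) For every ordered pair $(u,v)\in V\times V$, add a new edge $u^+v^-$ of cost $k$. The resulting graph has a perfect matching. Take one of minimum cost, let $M$ be the set of its edges that belong to $B$, and put $\mathcal P=\mathcal P_M$. The perfect matching uses $n-|M|$ new edges, so by (1) its cost is
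$$k|\mathcal P|+w\big(V\setminus V(\mathcal P)\big).$$

Take $a,b$ from Egerváry's theorem, and shift them so that $\min_{v\in V}a(v)=0$. The new edges give $b(u)-a(v)\le k$ for all $u,v$, so $b(u)\le k$ for all $u$. Thus (P1) holds, and $(a,b)$ is a $k$-potential of the required value.

(b) Starting again from $B$, add a set $L_0$ of $r$ new vertices to the left side and a set $R_0$ of $r$ new vertices to the right side. Join each new vertex to every vertex on the opposite side, old or new, by an edge of cost $0$. This graph has a perfect matching: take all the edges $v^+v^-$ and match $L_0$ to $R_0$.

Take a perfect matching of minimum cost, let $M$ be the set of its edges that belong to $B$, and put $\mathcal P=\mathcal P_M$. At most $r$ vertices of $V^+$ are matched into $R_0$, so $|M|\ge n-r$. By (1), we have $|\mathcal P|\le r$, and the minimum cost is $w(V\setminus V(\mathcal P))$.

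Take $a,b$ from Egerváry's theorem, and shift them so that $\max_{x\in L_0}b(x)=0$. Put $k=\min_{y\in R_0}a(y)$. The edges at $L_0$ show that $a\ge0$ on the whole right side, and in particular that $k\ge0$. The edges at $R_0$ show that $b\le k$ on the whole left side. So the restriction of $(a,b)$ to $V$ is a $k$-potential. Finally,
$$w\big(V\setminus V(\mathcal P)\big)=\operatorname{val}(a,b)+\sum_{x\in L_0}b(x)-\sum_{y\in R_0}a(y)\ \le\ \operatorname{val}(a,b)-kr.\qquad∎$$

## 4. Proofs of the main theorems

*Proof of Theorem 2.* Apply Lemma 5 to the potentials given by Lemma 6(a) and Lemma 6(b). ∎

*Proof of Theorem 1.* Every path of $H$ is a path of $D$, so $\pi_k(D)\le\pi_k(H)$ and $\lambda_k(H)\le\lambda_k(D)$. For the other two inequalities take $w\equiv1$, so that the sets in a $w$-bounded sequence are pairwise disjoint.

Let $k\ge1$, and take $\mathcal P$ and $S_1,\dots,S_k$ from Theorem 2(a). Extend $\mathcal P$ to a path partition of $H$ by adding each uncovered vertex as a one-vertex path. Bounding its $k$-norm gives
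$$\pi_k(H)\ \le\ k|\mathcal P|+|V\setminus V(\mathcal P)|\ \le\ \sum_{i=1}^k|S_i|\ \le\ \alpha_k(D).$$

Now let $r\ge1$, and take $k$, $\mathcal P$ and $S_1,\dots,S_k$ from Theorem 2(b). Extend the nonempty sets $S_i$ to a colouring of $D$ by making each remaining vertex a colour class. Bounding its $r$-norm gives
$$\chi_r(D)\ \le\ kr+n-\sum_{i=1}^k|S_i|\ \le\ |V(\mathcal P)|\ \le\ \lambda_r(H).\qquad∎$$

**The algorithm.** The proof constructs a path partition together with $k$ disjoint stable sets whose total size is at least its $k$-norm. It also constructs a colouring together with at most $r$ disjoint paths whose total order is at least its $r$-norm. We may assume $k\le n$ in the first construction and $r\le n$ in the second, where moreover $kr\le\sum_i|S_i|\le n$. Each construction therefore needs one depth-first search, one assignment problem with at most $2n$ vertices on each side, and at most $n$ applications of Lemma 4. Both run in polynomial time.

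## 5. Consequences

For a poset, the results of [12, 13] say that the numbers $\lambda_r$ and $\alpha_k$ are the partial sums of two conjugate partitions of $n$. The corresponding lower bounds hold in every digraph. As usual, partitions are padded with zeros.

**Corollary 7.** *For every digraph $D$ on $n$ vertices there is a partition $\mu=(\mu_1\ge\mu_2\ge\cdots)$ of $n$, with conjugate $\mu^*$, such that for all $r,k\ge1$,*
$$\lambda_r(D)\ge\mu_1+\dots+\mu_r\qquad\text{and}\qquad\alpha_k(D)\ge\mu^*_1+\dots+\mu^*_k.$$

*Proof.* Take $w\equiv1$. Put $\ell_0=0$, and for $r\ge1$ put $\ell_r=\lambda_r(H)$ and $\mu_r=\ell_r-\ell_{r-1}$. The numbers $\mu_r$ are nonnegative and sum to $n$, and the first inequality is immediate.

We show that they are nonincreasing. For any $k$-potential and any path $v_1\dots v_m$ of $H$, conditions (P2) and (P1) give
$$\sum_{j=1}^m\big(b(v_j)-a(v_j)\big)\le b(v_m)-a(v_1)\le k.$$
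Sum this over a packing attaining $\ell_s$, and apply (P3) to the uncovered vertices. This gives $\operatorname{val}(a,b)\le ks+n-\ell_s$ for every $s\ge0$.

For a given $r\ge1$, Lemma 6(b) supplies an integer $k$ and a $k$-potential of value at least $kr+n-\ell_r$. Hence $\ell_s\le\ell_r+k(s-r)$ for all $s\ge 0$. Taking $s=r+1$ and $s=r-1$ gives $\mu_{r+1}\le k\le\mu_r$.

Finally, let $k\ge1$ be arbitrary, take $\mathcal P$ from Theorem 2(a), and put $s=|\mathcal P|$. Then
$$\alpha_k(D)\ \ge\ ks+n-\ell_s\ =\ ks+\sum_{j>s}\mu_j\ \ge\ \sum_{j\ge1}\min\{\mu_j,k\}\ =\ \mu_1^*+\dots+\mu_k^*.\qquad∎$$

Next, one ordering of the vertices gives the Gallai–Milgram bound for all vertex subsets at once.

**Corollary 8.** *Every digraph $D$ has a linear order on its vertices with the following property. Every set $X\subseteq V$ is covered by at most $\alpha(D[X])$ disjoint paths of $D$, each increasing in this order. The paths may use vertices outside $X$.*

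*Proof.* Take a topological order of $H$. Apply Theorem 2(a) with $k=1$ and with $w$ the indicator function of $X$. Then $S_1\subseteq X$, and
$$|\mathcal P|+|X\setminus V(\mathcal P)|\le|S_1|\le\alpha(D[X]).$$
Add the vertices of $X\setminus V(\mathcal P)$ to $\mathcal P$ as one-vertex paths. ∎

Finally, both of Linial's inequalities are sharp for every underlying graph. The parameters $\alpha_k$ and $\chi_k$ depend only on that graph.

**Corollary 9.** *For every graph $G$ and every $k\ge1$,*
$$\alpha_k(G)=\max_D\pi_k(D)\qquad\text{and}\qquad\chi_k(G)=\min_D\lambda_k(D),$$
*where $D$ ranges over the orientations of $G$.*

*Proof.* Theorem 1 gives one inequality in each formula. For the other, consider disjoint stable sets $S_1,\dots,S_t$, and let $R$ be the set of remaining vertices. List the vertices in the order $S_1,\dots,S_t,R$, and orient every edge forwards. In this orientation $D$, each path meets each $S_i$ at most once.

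If $t=k$ and the sets $S_i$ cover $\alpha_k(G)$ vertices, then each path $P$ contains at most $\min\{|P|,k\}$ of these vertices. Hence $\pi_k(D)\ge\alpha_k(G)$.

If instead the $S_i$ are the classes of size at least $k$ in a colouring of minimum $k$-norm, then $\lambda_k(D)\le kt+|R|=\chi_k(G)$. ∎

## 6. The Begin–End conjecture is false

A digraph has the *BE-property* if, for every maximum stable set $S$, it has a path partition in which each path contains exactly one vertex of $S$ and begins or ends at that vertex. It is *BE-diperfect* if all its induced subdigraphs have the BE-property. A *blocking odd cycle* is a digraph whose underlying simple graph is an odd cycle, possibly a triangle, and which has two adjacent vertices that are each a source or a sink.

Sambinelli, Nunes da Silva and Lee conjectured that a digraph is BE-diperfect if and only if it has no induced blocking odd cycle; see [21, 6]. The conjecture is known to hold for digraphs with stability number two [7]. It fails for stability number three.

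**Theorem 10.** *There is a digraph with nine vertices and stability number three that has no induced blocking odd cycle and does not have the BE-property.*

*Proof.* Let $C=\{v_1,\dots,v_5\}$ and $S=\{s_1,s_2,s_3\}$. Define $D$ on $C\cup S\cup\{z\}$ by taking the eight *one-way* arcs
$$v_1v_2,\quad v_1v_5,\quad v_1s_2,\quad v_2s_1,\quad s_1v_3,\quad v_3v_4,\quad v_5v_4,\quad s_3v_4,$$
together with both arcs on each of the five pairs
$$\{v_2,v_3\},\quad\{v_5,s_2\},\quad\{z,s_1\},\quad\{z,s_2\},\quad\{z,s_3\}.$$

*There is no induced blocking odd cycle.* Two adjacent vertices cannot both be sources or both be sinks. So such a cycle would contain a source adjacent to a sink. In $D$, the former would be the tail of two one-way arcs, and the latter would be the head of two one-way arcs. The only vertex of the first kind is $v_1$, and the only vertex of the second kind is $v_4$. These two are not adjacent.

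*The stable set $S$ is maximum.* The underlying graph of $D[C]$ is a 5-cycle. A stable set containing $z$ avoids $S$ and has at most two vertices in $C$. A stable set avoiding $z$ lies in the union of the three cliques $\{v_2,v_3,s_1\}$, $\{v_1,v_5,s_2\}$ and $\{v_4,s_3\}$. Hence $\alpha(D)=3$.

*The BE-property fails for $S$.* Suppose the required partition into three paths exists. Deleting $S$ from these paths leaves a partition of $D-S$ into at most three paths. Since $z$ is isolated in $D-S$, at most two of them cover $C$. One of these, say $Q$, has at least three vertices.

The only three-vertex paths of $D[C]$ are
$$v_1v_2v_3,\qquad v_2v_3v_4,\qquad v_1v_5v_4.$$
So $Q$ begins in $\{v_1,v_2\}$ and ends in $\{v_3,v_4\}$. But no arc goes from $S$ to $\{v_1,v_2\}$, and no arc goes from $\{v_3,v_4\}$ to $S$. Thus $Q$ cannot be extended at either end by a vertex of $S$, a contradiction. ∎

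## 7. What remains open

Berge [2] conjectured a strengthening of Linial's first inequality. It states that for every path partition $\mathcal P$ of minimum $k$-norm, there are $k$ disjoint stable sets such that each $P\in\mathcal P$ meets $\min\{|P|,k\}$ of them. Aharoni, Hartman and Hoffman [1] proposed the analogous strengthening of the dual inequality. Our argument does not prove these statements. It controls the total size of the sets $S_i$, but one set may meet some path twice and miss another.

The argument does give Berge's conclusion when all the paths of $\mathcal P$ lie in one depth-first search forest $F$. Indeed, no set constructed in Lemma 4 contains both a vertex and one of its descendants. Each $S_i$ therefore meets each $P\in\mathcal P$ at most once, so $P$ contains at most $\min\{|P|,k\}$ vertices of $S_1\cup\dots\cup S_k$. The inequality $\sum_i|S_i|\ge\pi_k(D)$ then forces equality for every $P$.

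## References

1. R. Aharoni, I. Ben-Arroyo Hartman, A. J. Hoffman, Path partitions and packs of acyclic digraphs, *Pacific J. Math.* 118 (1985), 249–259.
2. C. Berge, $k$-optimal partitions of a directed graph, *European J. Combin.* 3 (1982), 97–101.
3. C. Berge, Diperfect graphs, *Combinatorica* 2 (1982), 213–222.
4. E. Berger, I. Ben-Arroyo Hartman, Proof of Berge's strong path partition conjecture for $k=2$, *European J. Combin.* 29 (2008), 179–192.
5. K. Cameron, On $k$-optimum dipath partitions and partial $k$-colourings of acyclic digraphs, *European J. Combin.* 7 (1986), 115–118.
6. C. A. de Paula Silva, C. Nunes da Silva, O. Lee, A family of counterexamples for a conjecture of Berge on $\alpha$-diperfect digraphs, arXiv:2207.08007.
7. C. A. de Paula Silva, C. Nunes da Silva, O. Lee, BE-diperfect digraphs with stability number two, *Electron. J. Combin.* 31(2) (2024), P2.43.
8. C. A. de Paula Silva, C. Nunes da Silva, O. Lee, Orthogonality between acyclic subdigraphs and paths in digraphs, arXiv:2603.17115.
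9. A. Frank, On chain and antichain families of a partially ordered set, *J. Combin. Theory Ser. B* 29 (1980), 176–184.
10. T. Gallai, On directed paths and circuits, in *Theory of Graphs (Tihany, 1966)*, Academic Press, 1968, 115–118.
11. T. Gallai, A. N. Milgram, Verallgemeinerung eines graphentheoretischen Satzes von Rédei, *Acta Sci. Math. (Szeged)* 21 (1960), 181–186.
12. C. Greene, Some partitions associated with a partially ordered set, *J. Combin. Theory Ser. A* 20 (1976), 69–79.
13. C. Greene, D. J. Kleitman, The structure of Sperner $k$-families, *J. Combin. Theory Ser. A* 20 (1976), 41–68.
14. I. Ben-Arroyo Hartman, Berge's conjecture on directed path partitions—a survey, *Discrete Math.* 306 (2006), 2498–2514.
15. D. Herskovics, Proof of Berge's path partition conjecture for $k\ge\lambda-3$, *Discrete Appl. Math.* 209 (2016), 137–143.
16. N. Linial, Extending the Greene–Kleitman theorem to directed graphs, *J. Combin. Theory Ser. A* 30 (1981), 331–334.
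17. B. Roy, Nombre chromatique et plus longs chemins d'un graphe, *Rev. Française Informat. Recherche Opérationnelle* 1 (1967), 129–132.
18. M. Saks, Some sequences associated with combinatorial structures, *Discrete Math.* 59 (1986), 135–166.
19. M. Sambinelli, C. N. Lintzmayer, C. Nunes da Silva, O. Lee, Berge's conjecture and Aharoni–Hartman–Hoffman's conjecture for locally in-semicomplete digraphs, arXiv:1708.06691.
20. M. Sambinelli, C. Nunes da Silva, O. Lee, On Linial's conjecture for spine digraphs, arXiv:1606.06765.
21. M. Sambinelli, C. Nunes da Silva, O. Lee, $\alpha$-Diperfect digraphs, *Discrete Math.* 345 (2022), 112759.
22. A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.
23. A. Sebő, Minmax relations for cyclically ordered digraphs, *J. Combin. Theory Ser. B* 97 (2007), 518–552.
24. R. Tarjan, Depth-first search and linear graph algorithms, *SIAM J. Comput.* 1 (1972), 146–160.
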